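# Semisimple tensor categories need not be pivotal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof, Gelaki, Nikshych and Ostrik asked whether every semisimple tensor category admits a pivotal structure, and whether it admits a spherical one. We answer both questions negatively. Over every field of characteristic zero we construct a braided semisimple tensor category with no pivotal structure, and another that has a pivotal structure but no spherical one. The main step shows that a universal construction, which turns a tensor category over a finite field into one in characteristic zero, creates no new pivotal structures.

## 1. Introduction

In a semisimple tensor category every object $V$ is isomorphic to its double dual $V^{**}$. A *pivotal structure* is a choice of such isomorphisms that is natural and compatible with tensor products. It is *spherical* if the resulting left and right traces agree.

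**Question** [EGNO, Question 4.8.3]. Does every semisimple tensor category admit a pivotal structure? A spherical structure?

**Previous results.** Work on this question has concentrated on fusion categories, which have finitely many simple objects.

- Etingof, Nikshych and Ostrik proved that the quadruple dual of a fusion category is monoidally trivial, and that pseudo-unitary fusion categories are spherical. They conjectured that every fusion category is pivotal [ENO, Theorem 2.6, Proposition 8.23, Conjecture 2.8].
- Hagge and Hong [HH] and Bartlett [B] expressed the obstruction in terms of signs.
- Czenky et al. [C+] developed an obstruction theory for extending pivotal structures to graded extensions.
- Li and Ruan [LR] showed that the conjecture for braided fusion categories is equivalent to a positivity statement about dimensions.

Non-pivotal tensor categories that are *not semisimple* are known; see for example [H]. To our knowledge, no semisimple counterexample to either part of the question was known over an algebraically closed field.

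**New results.** Let $k$ be any field of characteristic zero, for example $\mathbb C$.

**Theorem A.** *There is a braided semisimple tensor category over $k$, generated by one object, that has no pivotal structure. In particular, it has no spherical or ribbon structure.*

The second part of the question has a negative answer even for pivotal categories.

**Theorem B.** *There is a braided semisimple tensor category over $k$, generated by one object, that has a pivotal structure but no spherical structure.*

Both follow from a general transfer theorem. To a semisimple tensor category $\mathcal C$ over a finite field we attach a semisimple tensor category $L(\mathcal C)$ over $k$.

**Theorem C.** *Pivotal structures on $L(\mathcal C)$ are in canonical bijection with pivotal structures on $\mathcal C$. Under this bijection, spherical structures correspond to spherical structures.*

Over $\mathbb F_5$, a category can fail to be pivotal merely because $2$ has no square root. Extending scalars removes this obstruction. Theorem C says that passing to $L(\mathcal C)$ keeps it, even when $k$ is algebraically closed.

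**The method.** As remarked in Section 3, our construction agrees with an instance of the planar universal construction of Khovanov and Laugwitz [KL, §§3.1, 3.4]. There one linearizes a non-symmetric, set-theoretic monoidal category with duals and prescribes the values of closed diagrams. One then divides by the morphisms all of whose annular closures evaluate to zero.

We linearize $\mathcal C$ directly, with its addition forgotten. The result is the non-symmetric version of a category that Snowden [S] introduced to obtain symmetric tensor categories of fast growth. The semisimplicity argument in Section 3 is his, and rests on work of Kovács [Ko] and Kuhn [Ku]. Our inputs over $\mathbb F_5$ are Galois forms, in the sense of [EG], of cyclically graded Ising categories like those in [DNS].

**Scope.** Our examples have infinitely many simple objects. They do not settle the conjecture of [ENO] for fusion categories. They show that no proof of it, even in the braided case, can rely only on semisimplicity, rigidity and finite generation.

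## 2. Conventions and quoted results

A *semisimple tensor category* over a field is an essentially small, linear, semisimple abelian, rigid monoidal category. We require bilinear tensor product, finite-dimensional Hom spaces, objects of finite length, and $\operatorname{End}(\mathbf 1)$ equal to the ground field. Over an algebraically closed field this is the definition in [EGNO].

Write $D=(-)^{**}$. This is a linear monoidal functor, and a pivotal structure is a monoidal natural isomorphism $p:\mathrm{Id}\to D$. For $f\in\operatorname{End}(V)$ put
$$\operatorname{tr}_l f=\mathrm{ev}_{V^*}(p_Vf\otimes 1)\,\mathrm{coev}_V,\qquad \operatorname{tr}_r f=\mathrm{ev}_{V}(1\otimes fp_V^{-1})\,\mathrm{coev}_{V^*},$$
and let $d(V)=\operatorname{tr}_l(\mathrm{id}_V)$. We call $p$ spherical if $\operatorname{tr}_l=\operatorname{tr}_r$. Over an algebraically closed field this is equivalent to $d(V)=d(V^*)$ for all $V$.

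We use the following standard results.

**(F1)** Traces are linear and additive over direct sums. The function $d$ is invariant under isomorphism, additive and multiplicative. Also $\operatorname{tr}_r(\mathrm{id}_V)=d(V^*)$ [EGNO, §4.7].

**(F2)** In a pivotal semisimple tensor category over an algebraically closed field of any characteristic, $d(S)\ne0$ for every simple $S$ [EGNO, Proposition 4.8.4].

**(F3)** Suppose a rigid category with braiding $c$ has a natural automorphism $\theta$ of the identity functor with $\theta_{V\otimes W}=(\theta_V\otimes\theta_W)c_{W,V}c_{V,W}$. Then composing $\theta$ with the Drinfeld isomorphism gives a pivotal structure [EGNO, §§8.9–8.10].

**(F4)** An additive, idempotent complete linear category whose endomorphism algebras are all finite-dimensional and semisimple is semisimple abelian [J, Lemma 2].

**(F5)** If $\operatorname{char}k=0$, the algebra $k[M_n(\mathbb F_q)]$ of the multiplicative monoid of matrices is a product of matrix algebras over the group algebras $k[GL_r(\mathbb F_q)]$, $0\le r\le n$ [Ko; Ku].

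**(F6)** Let $T$ be an additive bijection of a finite-dimensional $\overline{\mathbb F}_q$-space $H$, with $T(xv)=x^qT(v)$ for all scalars $x$. Then $\overline{\mathbb F}_q\otimes_{\mathbb F_q}H^T\to H$ is an isomorphism. This is Lang's theorem for $GL_n$ [L].

## 3. The universal construction

In Sections 3 and 4, $\mathcal C$ is a semisimple tensor category over a finite field $\mathbb F$. A closed diagram in $\mathcal C$ is an element of $\operatorname{End}(\mathbf 1)=\mathbb F$. We evaluate it by
$$\alpha:\mathbb F\to k,\qquad \alpha(0)=0,\qquad \alpha(x)=1\ \text{ for }x\neq0 .$$

Define a $k$-linear category $P(\mathcal C)$ with one object $[V]$ for each object $V$ of $\mathcal C$. The space $\operatorname{Hom}([V],[W])$ is generated by symbols $[f]$, for $f\in\operatorname{Hom}_{\mathcal C}(V,W)$, subject only to
$$[0]=0,\qquad [xf]=[f]\quad(x\in\mathbb F^\times).$$
It therefore has a basis indexed by the lines in $\operatorname{Hom}_{\mathcal C}(V,W)$. Set
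$$[g][f]=[gf],\qquad [V]\otimes[W]=[V\otimes W],\qquad [f]\otimes[g]=[f\otimes g].$$
The associativity and unit constraints are the brackets of those of $\mathcal C$.

Let $L(\mathcal C)$ be the idempotent completion of the additive envelope of $P(\mathcal C)$. The functor $[-]:\mathcal C\to L(\mathcal C)$ is monoidal, but it is not additive.

**Proposition 1.** *$L(\mathcal C)$ is a semisimple tensor category over $k$. It is braided if $\mathcal C$ is. It is generated by one object if $\mathcal C$ has finitely many simple objects.*

*Proof.* Let $\iota_i,\pi_i$ be the inclusions and projections of $V_1\oplus\dots\oplus V_n$. Since $[0]=0$, we have $[\pi_i][\iota_j]=\delta_{ij}\,\mathrm{id}$. So $\bigoplus[V_i]$ is a direct summand of $[\bigoplus V_i]$. Hence every object of $L(\mathcal C)$ is a direct summand of some $[V]$.

By Wedderburn's theorems, $\operatorname{End}(V)\cong\prod_iM_{n_i}(\mathbb F_{q_i})$. The $k$-algebra of this multiplicative monoid is $\bigotimes_ik[M_{n_i}(\mathbb F_{q_i})]$. By (F5) it is a product of matrix algebras over group algebras of finite groups, so it is semisimple. Its quotient $\operatorname{End}([V])$ is then semisimple, as is $e\operatorname{End}([V])e$ for every idempotent $e$. By (F4), $L(\mathcal C)$ is semisimple abelian.

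Clearly $\operatorname{End}([\mathbf 1])=k$. Monoidal functors preserve duals, so each $[V]$ has left and right duals, and so do its direct summands. A braiding $c$ on $\mathcal C$ gives the braiding $[c]$.

Finally, suppose $\mathcal C$ has finitely many simple objects. Let $G$ be their direct sum together with an extra copy of $\mathbf 1$. Then $G^{\otimes n}$ contains each simple object at least $2^{n-1}$ times. Thus every $[V]$ is a direct summand of a tensor power of $[G]$. ∎

**Remark.** The category $P(\mathcal C)$ is exactly the universal construction for $\alpha$. Call a formal sum $\sum\lambda_if_i$ of morphisms $V\to W$ *negligible* if
$$\sum\lambda_i\,\alpha\big(t\,(1_A\otimes f_i\otimes1_B)\,s\big)=0$$
for all $s:\mathbf 1\to A\otimes V\otimes B$ and $t:A\otimes W\otimes B\to\mathbf 1$. The defining relations of $P(\mathcal C)$ are negligible.

Conversely, suppose $x=\sum\lambda_i[f_i]\ne0$. Then $y=(x\otimes1)[\mathrm{coev}_V]$ is a nonzero morphism out of the unit, so it has a left inverse by Proposition 1. Hence $[t]y\neq0$ for some $t:W\otimes V^*\to\mathbf 1$, and the sum is not negligible.

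## 4. Proof of Theorem C

**Lemma 2.** *The map*
$$\operatorname{Hom}(V,V')\otimes_{\mathbb F}\operatorname{Hom}(W,W')\to\operatorname{Hom}(V\otimes W,V'\otimes W')$$
*is injective. In particular, if $f$ and $g$ are nonzero, then $f\otimes g$ is nonzero, and its line determines the lines of $f$ and $g$.*

*Proof.* Put $A={}^*V\otimes V'$ and $B=W'\otimes W^*$. Duality identifies the map with
$$\operatorname{Hom}(\mathbf 1,A)\otimes_{\mathbb F}\operatorname{Hom}(\mathbf 1,B)\to\operatorname{Hom}(\mathbf 1,A\otimes B).$$
Let $\mathbf 1^{\oplus a}$ and $\mathbf 1^{\oplus b}$ be the $\mathbf 1$-isotypic summands of $A$ and $B$. Their coordinate inclusions are bases of the two spaces on the left. The tensor products of these inclusions are the coordinate inclusions of a summand $\mathbf 1^{\oplus ab}$ of $A\otimes B$, so they are linearly independent. ∎

Choose duals in $L(\mathcal C)$ so that $[V]^*=[V^*]$, with duality maps $[\mathrm{ev}_V]$ and $[\mathrm{coev}_V]$. The double dual then sends $[f]$ to $[Df]$, and its monoidal structure is the bracket of that of $D$. A pivotal structure $b$ on $\mathcal C$ therefore gives a pivotal structure $[b]$ on $P(\mathcal C)$, which extends uniquely to $L(\mathcal C)$. We show that $b\mapsto[b]$ is a bijection.

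We suppress the unit constraints and the canonical isomorphisms
$$D\mathbf 1\cong\mathbf 1,\qquad D(V\otimes W)\cong DV\otimes DW,\qquad D(V\oplus W)\cong DV\oplus DW.$$
These are isomorphisms in $\mathcal C$, so composing with their brackets only relabels basis vectors. All direct sums and matrices below are formed in $\mathcal C$.

Let $p$ be a pivotal structure on $L(\mathcal C)$, and write $p_V:[V]\to[DV]$ for its component at $[V]$. Let $S(V)$ be the set of nonzero $f:V\to DV$ such that the basis vector $[f]$ has nonzero coefficient in $p_V$. It is closed under nonzero scalars. It is nonempty for $V\ne0$, because $p_V$ is invertible.

Naturality of $p$ gives, for every isomorphism $u:V\to W$,
$$S(W)=D(u)\,S(V)\,u^{-1}.\tag{1}$$
By Lemma 2, no cancellation occurs when $p_{V\otimes W}=p_V\otimes p_W$ is expanded. Hence
$$S(V\otimes W)=\{f\otimes g: f\in S(V),\ g\in S(W)\}.\tag{2}$$

Let $E=\mathbf 1\oplus\mathbf 1$, so that $S(E)\subset M_2(\mathbb F)$. Since $V\otimes E\cong V\oplus V$, equations (1) and (2) give
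$$S(V\oplus V)=\left\{\begin{pmatrix}g_{11}f&g_{12}f\\ g_{21}f&g_{22}f\end{pmatrix}: f\in S(V),\ g\in S(E)\right\}.\tag{3}$$
For $h\in\operatorname{End}(V)$, let $u_h=\begin{pmatrix}1&h\\0&1\end{pmatrix}\in\operatorname{Aut}(V\oplus V)$.

**Step 1: $S(E)$ consists of scalar matrices.**

The functor $D$ acts as the identity on matrices over $\mathbb F$. So by (1), $S(E)$ and $S(E\oplus E)$ are stable under conjugation.

Suppose $g\in S(E)$ is not scalar. After conjugating, we may assume $g_{21}\ne0$. Take any $f\in S(E)$ and form the block matrix $M=(g_{ij}f)\in S(E\oplus E)$. For $h\in M_2(\mathbb F)$, the first block column of $u_hMu_h^{-1}$ has entries
$$g_{11}f+g_{21}hf\qquad\text{and}\qquad g_{21}f .$$
By (3), all blocks of $u_hMu_h^{-1}$ lie on one line. Thus $hf\in\mathbb Ff$ for every $h$. A nonzero column of $f$ is then an eigenvector of every $2\times2$ matrix, which is impossible.

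**Step 2: $D(h)f=fh$ for all $f\in S(V)$ and $h\in\operatorname{End}(V)$.**

By Step 1 and (3), $S(V\oplus V)$ consists of the matrices $\operatorname{diag}(f,f)$ with $f\in S(V)$. By (1) it contains
$$D(u_h)\begin{pmatrix}f&0\\0&f\end{pmatrix}u_h^{-1}=\begin{pmatrix}f&D(h)f-fh\\0&f\end{pmatrix}.$$
So the upper right entry vanishes.

**Step 3: for $V^+=\mathbf 1\oplus V$, there is a unique $b_V:V\to DV$ with $p_{V^+}=[1\oplus b_V]$.**

Apply Step 2 to the projector of $V^+$ onto $\mathbf 1$. It shows that each $f\in S(V^+)$ has the form $f_0\oplus f_1$, with $f_0\in\mathbb F$ and $f_1:V\to DV$.

Let $f,g\in S(V^+)$. By (2), $f\otimes g\in S(V^+\otimes V^+)$. With respect to the decomposition
$$V^+\otimes V^+=\mathbf 1\oplus V\oplus V\oplus(V\otimes V),$$
we have
$$f\otimes g=f_0g_0\oplus f_0g_1\oplus g_0f_1\oplus(f_1\otimes g_1).$$
Apply Step 2 to the endomorphism that maps the second summand identically onto the third and kills the other summands. This gives
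$$f_0g_1=g_0f_1.\tag{4}$$

Let $\iota:\mathbf 1\to V^+$ be the inclusion. Since $p_{\mathbf 1}=\mathrm{id}$, naturality gives
$$p_{V^+}[\iota]=[D\iota]\neq0.\tag{5}$$
So some $f\in S(V^+)$ has $f_0\ne0$. Rescale it to the form $f=1\oplus b_V$. By (4), every $g\in S(V^+)$ equals $g_0f$. Hence $p_{V^+}$ is a multiple of $[1\oplus b_V]$, and (5) shows that the coefficient is $1$.

Uniqueness follows by comparing first entries:
$$[1\oplus x]=[1\oplus y]\quad\Longrightarrow\quad x=y.\tag{6}$$

**Step 4: $b$ is a pivotal structure on $\mathcal C$, and $p=[b]$.**

For $h:V\to W$, naturality of $p$ with respect to $[1\oplus h]$ gives
$$[1\oplus b_Wh]=[1\oplus D(h)b_V].$$
By (6), $b$ is natural.

Next, $p_{V^+\otimes W^+}=[(1\oplus b_V)\otimes(1\oplus b_W)]$. The object $(V\otimes W)^+$ is a direct summand of $V^+\otimes W^+$. Naturality with respect to its inclusion and projection gives
$$[1\oplus b_{V\otimes W}]=[1\oplus(b_V\otimes b_W)].$$
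By (6), $b_{V\otimes W}=b_V\otimes b_W$. Restricting in the same way from $V^+$ to $V$ gives $p_V=[b_V]$.

For $V\neq0$, write $p_V^{-1}=\sum\lambda_i[g_i]$. Then $\sum\lambda_i[g_ib_V]=[\mathrm{id}_V]$, so some $g_ib_V$ is a nonzero multiple of $\mathrm{id}_V$. Thus $b_V$ has a left inverse, and similarly a right inverse. Finally, $b_{\mathbf 1}$ is an invertible scalar equal to its own square, so $b_{\mathbf 1}=1$.

This proves that $b\mapsto[b]$ is surjective. It is injective by (6), since every pivotal structure on $\mathcal C$ satisfies $b_{V^+}=1\oplus b_V$.

**Step 5: sphericality.**

For $f\in\operatorname{End}(V)$, the traces for $[b]$ and $b$ are related by
$$\operatorname{tr}_l[f]=\alpha(\operatorname{tr}_lf),\qquad \operatorname{tr}_r[f]=\alpha(\operatorname{tr}_rf).$$
If $b$ is spherical, the two traces therefore agree on every $[V]$, and hence on all direct summands.

Conversely, suppose $[b]$ is spherical, and let $f\in\operatorname{End}(V)$. The endomorphism $(-\operatorname{tr}_lf)\oplus f$ of $V^+$ has left trace $0$ and right trace $\operatorname{tr}_rf-\operatorname{tr}_lf$. Hence $\alpha(\operatorname{tr}_rf-\operatorname{tr}_lf)=0$, which means $\operatorname{tr}_rf=\operatorname{tr}_lf$. ∎

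## 5. Two braided categories over $\mathbb F_5$

Let $K=\overline{\mathbb F}_5$ and $\varphi(x)=x^5$. Fix $\zeta\in K$ with $\zeta^8=-1$, and put $\tau=(\zeta^2+\zeta^{-2})/2$. Then
$$\zeta^4\in\mathbb F_5,\qquad \tau^2=\tfrac12,\qquad \varphi(\tau)=-\tau .$$

### 5.1 Graded Ising categories

The Ising category $\mathcal I$ has simple objects $1,\psi,\sigma$, with
$$\psi\otimes\psi=1,\qquad\psi\otimes\sigma=\sigma\otimes\psi=\sigma,\qquad\sigma\otimes\sigma=1\oplus\psi.$$
Its associativity and braiding coefficients are all equal to $1$, except for
$$F^{\sigma\sigma\sigma}_\sigma=\tau\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad F^{\psi\sigma\psi}_\sigma=F^{\sigma\psi\sigma}_\psi=-1,$$
$$R^{\psi\psi}_1=-1,\qquad R^{\psi\sigma}_\sigma=R^{\sigma\psi}_\sigma=\zeta^4,\qquad R^{\sigma\sigma}_1=\zeta,\qquad R^{\sigma\sigma}_\psi=\zeta^{-3}.$$
With $e^{-\pi i/8}$ in place of $\zeta$, these are the standard complex data [RSW, §5.3]. The pentagon and hexagon equations are therefore identities in $\mathbb Z[\frac12][x]/(x^8+1)$, and they also hold in $K$. Since $\tau\neq0$, the object $\sigma$ is still self-dual. So $\mathcal I$ is a braided semisimple tensor category over $K$.

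For $a\in\{1,-1\}$, give $\mathrm{Vec}_{\mathbb Z/16}$ the trivial associator and the braiding $\zeta^{amn}$ in degrees $m,n$. Let $\mathcal B_a$ be the full tensor subcategory of $\mathrm{Vec}_{\mathbb Z/16}\boxtimes\mathcal I$ with the 24 simple objects
$$(n,1),\ (n,\psi)\quad(n\text{ even}),\qquad\qquad(n,\sigma)\quad(n\text{ odd}).$$
Its associativity coefficients are those of $\mathcal I$. Its braiding on the summand $(m+n,u)$ of $(m,s)\otimes(n,t)$ is $\zeta^{amn}R^{st}_u$.

### 5.2 A Frobenius autoequivalence

Put $r=5$ if $a=1$, and $r=1$ if $a=-1$. In both cases
$$a(5-r^2)\equiv-4\pmod{16}.\tag{7}$$
For $m\in\mathbb Z/16$, write $m=2m'+m_0$ with $m_0\in\{0,1\}$ and $m'\in\mathbb Z/8$. Define
$$J(m,n)=(-1)^{m'n}.$$

Let $\Phi:\mathcal B_a\to\mathcal B_a$ be the additive equivalence that sends $(n,s)$ to $(rn,s)$ and applies $\varphi$ to the matrix entries of morphisms. It preserves the fusion rules. Define $\Phi Y\otimes\Phi Y'\to\Phi(Y\otimes Y')$ to be multiplication by $J(m,n)$ when $Y,Y'$ have degrees $m,n$.

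**Lemma 3.** *This makes $\Phi$ a braided monoidal functor.*

*Proof.* The unit conditions hold because $J(0,n)=J(m,0)=1$.

For simple objects of degrees $l,m,n$ with associativity matrix $F$, the monoidal condition is
$$\varphi(F)\,J(l,m)\,J(l+m,n)=F\,J(m,n)\,J(l,m+n).$$
Since $(l+m)'=l'+m'+l_0m_0$, the product of the four signs is $(-1)^{l_0m_0n_0}$. The factor $\tau$ occurs in $F$ exactly when all three degrees are odd, so $\varphi(F)=(-1)^{l_0m_0n_0}F$. The condition follows.

Compatibility with the braiding is the equation
$$\varphi(\zeta^{amn}R^{st}_u)\,J(m,n)=\zeta^{ar^2mn}R^{st}_u\,J(n,m).$$
The listed coefficients satisfy $\varphi(R^{st}_u)=\zeta^{4m_0n_0}R^{st}_u$. By (7), the equation reduces to
$$\zeta^{-4(mn-m_0n_0)}=(-1)^{m'n+n'm}.$$
This holds because $mn-m_0n_0=4m'n'+2(m'n_0+n'm_0)$ and $\zeta^8=-1$. ∎

### 5.3 The fixed category

Let $\mathcal C_a$ be the category of pairs $(Y,u)$, where $Y\in\mathcal B_a$ and $u:\Phi Y\to Y$ is an isomorphism. A morphism $(Y,u)\to(Y',u')$ is a morphism $f:Y\to Y'$ with $fu=u'\Phi(f)$. The tensor product of these two objects is $Y\otimes Y'$ with the isomorphism
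$$\Phi(Y\otimes Y')\cong\Phi Y\otimes\Phi Y'\xrightarrow{u\otimes u'}Y\otimes Y'.$$

**Lemma 4.**

1. *$\mathcal C_a$ is a braided semisimple tensor category over $\mathbb F_5$ with finitely many simple objects.*
2. *A pivotal structure on $\mathcal C_a$ extends to one on $\mathcal B_a$, which is spherical if the original one is. Its dimension function satisfies*
$$d(\Phi Z)=d(Z)^5\qquad(Z\in\mathcal B_a).\tag{8}$$

*Proof.* (1) By Lemma 3, the associator and braiding of $\mathcal B_a$ are morphisms of $\mathcal C_a$. Since $\Phi(Y^*)$ is a dual of $\Phi Y$, the map $u$ induces an isomorphism $\Phi(Y^*)\to Y^*$ for which evaluation and coevaluation are morphisms of $\mathcal C_a$. The same holds for duals on the other side. Direct sums and images of idempotents are inherited from $\mathcal B_a$.

Applying (F6) to $T(f)=u'\Phi(f)u^{-1}$ gives
$$K\otimes_{\mathbb F_5}\operatorname{Hom}_{\mathcal C_a}\big((Y,u),(Y',u')\big)\cong\operatorname{Hom}_{\mathcal B_a}(Y,Y').\tag{9}$$
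In particular $\operatorname{End}(\mathbf 1)=\mathbb F_5$. Each endomorphism algebra of $\mathcal C_a$ is finite-dimensional and becomes semisimple over $K$, so it is semisimple. By (F4), $\mathcal C_a$ is semisimple.

By (9), non-isomorphic simple objects of $\mathcal C_a$ have no common simple summand in $\mathcal B_a$. So there are at most 24 of them.

(2) The direct sum of all simple objects of $\mathcal B_a$ is isomorphic to its image under $\Phi$. Hence every $Z\in\mathcal B_a$ is a direct summand of $Y$ for some $(Y,u)\in\mathcal C_a$. Together with (9), this shows that the forgetful functor identifies $\mathcal B_a$, as a monoidal category, with the idempotent completion of $K\otimes_{\mathbb F_5}\mathcal C_a$.

So a pivotal structure on $\mathcal C_a$ extends to $\mathcal B_a$. The traces on $\operatorname{End}_{\mathcal B_a}(Y)$ are the $K$-linear extensions of the $\mathbb F_5$-valued traces on $\operatorname{End}_{\mathcal C_a}(Y,u)$. In particular, sphericality is preserved.

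Under (9), the map $T(f)=u\Phi(f)u^{-1}$ is $\varphi\otimes\mathrm{id}$. Therefore $\operatorname{tr}_l(Tf)=(\operatorname{tr}_lf)^5$. If $e$ is an idempotent with image $Z$, then $T(e)$ is an idempotent with image isomorphic to $\Phi Z$. This gives (8). ∎

### 5.4 The obstructions

Put $X=(1,\sigma)$.

**Proposition 5.** *$\mathcal C_1$ has no pivotal structure.*

*Proof.* Here $r=5$, so the fusion rules give
$$X^{\otimes5}\cong(5,\sigma)^{\oplus4}=(\Phi X)^{\oplus4}.$$
Suppose $\mathcal C_1$ has a pivotal structure, and extend it to $\mathcal B_1$. By (F1) and (8),
$$d(X)^5=4\,d(\Phi X)=4\,d(X)^5.$$
Since $3\ne0$ in $K$, this forces $d(X)=0$, contradicting (F2). ∎

**Proposition 6.** *$\mathcal C_{-1}$ has a pivotal structure but no spherical structure.*

*Proof.* Here $r=1$, so $\Phi$ fixes every simple object.

Put $\theta_1=1$, $\theta_\psi=-1$ and $\theta_\sigma=\zeta^{-1}$. The coefficients in §5.1 satisfy $\theta_u=\theta_s\theta_tR^{st}_uR^{ts}_u$ whenever $u$ occurs in $s\otimes t$. Define a natural automorphism $\theta$ of the identity functor of $\mathcal B_{-1}$ by
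$$\theta_{(n,s)}=\zeta^{2n-n^2}\theta_s .$$
It satisfies the equation in (F3), because
$$\zeta^{2(m+n)-(m+n)^2}=\zeta^{2m-m^2}\,\zeta^{2n-n^2}\,\zeta^{-2mn}.$$

For even $n$, the value of $\theta$ is $\pm\zeta^{2n-n^2}$. For odd $n$, it is $\zeta^{-(n-1)^2}$. Both exponents are divisible by $4$, so all values lie in $\mathbb F_5$. Thus $\Phi(\theta_Y)=\theta_{\Phi Y}$ for every $Y$. For $(Y,u)\in\mathcal C_{-1}$, naturality gives
$$\theta_Yu=u\,\theta_{\Phi Y}=u\,\Phi(\theta_Y).$$
So $\theta$ descends to $\mathcal C_{-1}$, which is pivotal by (F3).

Now take any pivotal structure on $\mathcal C_{-1}$ and extend it to $\mathcal B_{-1}$. By (8), $d(X)=d(X)^5$, so $d(X)\in\mathbb F_5$. By (F2), $d(X)\ne0$. The isomorphism $(0,\psi)\otimes X\cong X$ then gives $d(0,\psi)=1$. Since $X\otimes X^*\cong\mathbf 1\oplus(0,\psi)$, we obtain
$$d(X)\,d(X^*)=2.$$
If the structure were spherical, we would have $d(X)^2=2$. But $2$ is not a square in $\mathbb F_5$. ∎

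## 6. Proofs of Theorems A and B

By Lemma 4 and Proposition 1, $L(\mathcal C_1)$ and $L(\mathcal C_{-1})$ are braided semisimple tensor categories over $k$, each generated by one object.

By Theorem C and Proposition 5, $L(\mathcal C_1)$ has no pivotal structure. By (F3) it has no ribbon structure either. This proves Theorem A.

By Theorem C and Proposition 6, $L(\mathcal C_{-1})$ has a pivotal structure but no spherical structure. This proves Theorem B. ∎

**Remaining cases.** For the generator $[G]$ of Proposition 1,
$$\dim_k\operatorname{End}([G]^{\otimes n})=\frac{5^{N}-1}{4},\qquad N=\dim_{\mathbb F_5}\operatorname{End}(G^{\otimes n})\ge4^n .$$
So both examples have doubly exponential growth. We do not know whether counterexamples of at most exponential growth exist, or whether any exist over algebraically closed fields of positive characteristic.
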